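# Knapsack in Almost $\sqrt{n\,w_{\max}\,p_{\max}}$ Time via Sparse Monotone Min-Plus Convolution and Repricing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every constant $\gamma>0$ the optimal value of a 0-1 Knapsack instance can be computed in randomized time $\widetilde O(n+(n\,w_{\max}\,p_{\max})^{1/2+\gamma})$. Here $n$ is the number of items, $w_{\max}$ is the largest weight and $p_{\max}$ is the largest profit. Up to $\gamma$, this is the square root of Pisinger's classical bound. Inside the product, $n$ may be replaced by $\min\{n,w_{\max},p_{\max}\}$, so the result also strengthens the $\widetilde O(n+t\sqrt{p_{\max}})$ bound of Bringmann, Dürr and Polak, where $t$ is the capacity.

The same algorithm weakly approximates the optimal value in time $\widetilde O(n+\sqrt{\min\{n,1/\varepsilon\}}\cdot\varepsilon^{-1-\gamma})$. This lowers the best known exponent of $1/\varepsilon$ from $7/4$ to $3/2+\gamma$.

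We use two tools. The first is a convolution algorithm for one monotone and one sparse sequence. The second is a decomposition of Knapsack into subproblems in which only few items change. It preserves, up to a small factor, both the total length and the total profit range of the dynamic programming tables.

## 1 Introduction

A Knapsack instance consists of $n$ items with positive integer weights $w_i$ and profits $p_i$, and a capacity $t$. The goal is to compute $\mathrm{OPT}=\mathrm{OPT}(t)$, the largest total profit of a set of items of total weight at most $t$. The problem is NP-hard, but Bellman's dynamic program [Bel57] solves it in time $O(nt)$.

The capacity can be $n$ times larger than any single weight. Much work has therefore gone into running times that depend only on $n$, the largest weight $w_{\max}$ and the largest profit $p_{\max}$; see Table 1. Monotone min-plus convolution [CDXZ22] gives substantial savings when weights and profits are both small. Bringmann, Dürr and Polak [BDP24] used it to obtain time $\widetilde O(n+t\sqrt{p_{\max}})$ and three related bounds. All four depend on $t$ or $\mathrm{OPT}$.

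**Table 1.** Pseudopolynomial-time algorithms for Knapsack. Here $c>0$ is a small constant, which comes from the recent subquadratic algorithms for min-plus convolution of polynomially bounded integers, beginning with [AV26].

| Reference | Running time |
|---|---|
| Bellman [Bel57] | $O(n\min\{t,\mathrm{OPT}\})$ |
| Pisinger [Pis99] | $O(n\,w_{\max}p_{\max})$ |
| Kellerer and Pferschy [KP04] | $\widetilde O(n+\min\{t\,w_{\max},\mathrm{OPT}\,p_{\max}\})$ |
| Bringmann and Cassis [BC22] | $\widetilde O(n+(t+\mathrm{OPT})^{3/2})$ |
| He and Xu [HX24] | $\widetilde O(n^{3/2}\min\{w_{\max},p_{\max}\})$ |
| Bringmann [Bri24], Jin [Jin24] | $\widetilde O(n+\min\{w_{\max},p_{\max}\}^2)$ |
| Bringmann, Dürr and Polak [BDP24] | $\widetilde O(n+\min\{t\sqrt{p_{\max}},\mathrm{OPT}\sqrt{w_{\max}}\})$ |
| Bringmann, Dürr and Polak [BDP24] | $\widetilde O(n+(n\,w_{\max}p_{\max})^{1/3}\min\{t,\mathrm{OPT}\}^{2/3})$ |
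| Zhou [Zho26] | $\widetilde O(n+w_{\max}^{2-c})$ |
| Theorem 1 | $\widetilde O(n+(\min\{n,w_{\max},p_{\max}\}\,w_{\max}p_{\max})^{1/2+\gamma})$ |

### 1.1 Our results

**Theorem 1.** *For every constant $\gamma>0$ there is a randomized algorithm that computes $\mathrm{OPT}$ with high probability in time*
$$\widetilde O\Big(n+\big(\min\{n,w_{\max},p_{\max}\}\cdot w_{\max}\cdot p_{\max}\big)^{1/2+\gamma}\Big).$$

For comparison, let $w_{\max}=p_{\max}=w$, let $t$ be of order $nw$, and ignore $\gamma$. For $n=w$ the earlier bounds are close to $w^2$, and ours is $w^{3/2}$. For $n=\sqrt w$ the best earlier bound in Table 1 is $w^{7/4}$, and ours is $w^{5/4}$. This is polynomially below $n\,w_{\max}$, the running time whose existence is asked for in [BDP24].

Up to $\gamma$, all four bounds of [BDP24] follow. For the first two, use $w_{\max}\le t$ and $p_{\max}\le\mathrm{OPT}$. For the third, put $D=\min\{n,w_{\max}\}$ and run the better of Theorem 1 and the classical $\widetilde O(n+Dt)$-time algorithms. We have $\min\{\sqrt{Dw_{\max}p_{\max}},Dt\}\le(nw_{\max}p_{\max})^{1/3}t^{2/3}$. The fourth bound is symmetric.

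**Weak approximation.** A weak approximation may err by a factor $1+\varepsilon$ in both profit and weight. For Unbounded Knapsack this is possible in time $\widetilde O(n+\varepsilon^{-3/2})$ [BC22]. For 0-1 Knapsack the best known time is $\widetilde O(n+\varepsilon^{-7/4})$, due to Chen, Lian, Mao and Zhang [CLMZ25]. We close this gap up to $\gamma$, and we go below it when there are few items.

**Theorem 2.** *For every constant $\gamma>0$ there is a randomized algorithm that, given $\varepsilon\in(0,1)$, with high probability computes a number $v$ with $\mathrm{OPT}(t)/(1+\varepsilon)\le v\le\mathrm{OPT}((1+\varepsilon)t)$ in time*
$$\widetilde O\big(n+\sqrt{\min\{n,1/\varepsilon\}}\cdot\varepsilon^{-1-\gamma}\big).$$

Both algorithms compute values. We do not address the reconstruction of a solution.

**Can the exponent be improved?** After rescaling, the construction in [BDP24, Section 5] turns the verification of a monotone min-plus convolution, of length $n$ and with entries $O(n)$, into a Knapsack instance with $w_{\max},p_{\max}=O(n)$. The best known time for that problem is $\widetilde O(n^{3/2})$. Any exponent below $1/2$ in Theorem 1 would improve it.

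### 1.2 Technical overview

**Sparse monotone convolution.** Suppose that an optimal solution differs from a known set in only few items. By color coding [Bri17], it suffices to perform a few steps of the form "change at most one item from this list". Each step convolves a monotone table with a sequence that has at most $n$ finite entries. The method of Chi, Duan, Xie and Zhang [CDXZ22] can be made to exploit this sparsity.

**Theorem 3.** *Let $Y[0\dots 2N-1]$ be a non-increasing integer sequence whose values lie in a range of length $M$. Let $(x_1,c_1),\dots,(x_a,c_a)$ be integer pairs with $0\le x_i<N$. Then all values $Z[j]=\min_i\,(c_i+Y[j-x_i])$ with $N\le j<2N$ can be computed in expected time $\widetilde O(N+a+\sqrt{aNM})$.*

For $a\approx n$, $N\approx w_{\max}$ and $M\approx p_{\max}$ this is the bound we want.

**Repricing.** In general an optimal solution differs from the greedy one in many items. We handle this by a recursion in which items carry integer labels besides their weights. A subproblem is described by a price vector and a budget for deviating from the choices that these prices suggest.

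We first set aside a collection of items of which only few can change. If the remaining items are nearly integral with respect to some frequency, we record this as a new label. Otherwise fractional solutions away from the boundary can be rounded at small cost. The solutions that still matter are then close to the fractional optimum or close to the boundary, and we cover them by smaller subproblems with new prices.

The shape of this recursion is that of the integer programming algorithm of Chen, Mao and Zhang [CMZ26b], which builds on the Subset Sum work [CMZ26a]; see also Jin and Mao [JM26]. These works already use additional coordinates, a reserve of items that repairs rounding errors, and coverings by Macbeath regions. We need two further properties.

- It is not enough that the tables have total length about $w_{\max}$. If each of $T$ tables had length $w_{\max}/T$ and range $p_{\max}$, then Theorem 3 would lose a factor $\sqrt T$. We show that the ranges also add up to about $p_{\max}$ (Lemma 14(d)).
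- For Theorem 2, table lengths must be measured at a resolution much coarser than the precision of the weights. We therefore keep every subproblem long in the direction of unused capacity.

We prove the decomposition from scratch. A short Fourier argument takes the place of structure theorems for subset sums.

### 1.3 Outline

Section 2 introduces notation. Section 3 treats solutions with few changes, and Section 4 develops the decomposition. Sections 5 and 6 prove Theorems 1 and 2. Theorem 3 is proved in Appendix A.

## 2 Preliminaries

We write $y_+=\max\{y,0\}$, and $\langle y\rangle$ for the distance from $y$ to the nearest integer. A set of items $x$ has weight $w(x)$ and profit $p(x)$. By $\mathrm{OPT}_J(t)$ we denote the optimum for the item set $J$, which is $-\infty$ for $t<0$. The notation $\widetilde O$ hides factors polylogarithmic in $n$, $1/\varepsilon$ and the input numbers.

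**Parameters.** Fix a constant $\beta\in(0,1/20]$ and an integer $U\ge n$. Put
$$\kappa=\lceil U^\beta\rceil,\qquad K=\kappa^4,\qquad d_0=\lceil 3/\beta\rceil+1,\qquad R=\lfloor\kappa^{1/(10d_0)}\rfloor .$$
Hidden constants may depend on $\beta$, *except for the exponent in $K^{O(1)}$, which is absolute*. We take $U$ large enough that all constants and polylogarithmic factors below are much smaller than $R$. All dimensions are $O(1)$, and all numbers are rationals with $O(\log U)$ bits.

Weights are positive integers bounded by $\hat w$, and they take $D$ distinct values. We fix an integer *resolution* $\delta$ with $K\le\delta\le\hat w$, and we put $W=4K\hat w$ and $e=(1,0,\dots,0)$.

**Convex geometry.** Our norms on $\mathbb R^d$ are polyhedral with $O(1)$ facets. Let $\|\cdot\|$ have unit ball $A$, dual norm $\|\cdot\|_*$, and successive minima $\mu_1\le\dots\le\mu_d$ with respect to $\mathbb Z^d$. We use the following standard facts; see [GL87] and [TV06, Chapter 3].

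- **(G1)** Every translate of $O(1)\cdot A$ contains $O(|A\cap\mathbb Z^d|)$ lattice points. If $\mu_d\le1$, then $|A\cap\mathbb Z^d|=\Theta(\operatorname{vol}A)$.
- **(G2)** Both $\mu_1\cdots\mu_d$ and the volume of the dual unit ball are $\Theta(1/\operatorname{vol}A)$. Moreover, $\mu_d\cdot\min_{f\in\mathbb Z^d\setminus\{0\}}\|f\|_*=\Theta(1)$.
- **(G3)** If $\|f\|_*=1$ and $0<\theta\le1$, then $\{\tau\in A:|f\cdot\tau|\le\theta\}$ has volume $\Theta(\theta\operatorname{vol}A)$. If $\lambda e\in A$, then the projection of $A$ along $e$ has $(d-1)$-dimensional volume $O(\operatorname{vol}A/\lambda)$.

In fixed dimension, closest lattice vectors can be found in time $\widetilde O(1)$, and the lattice points of a polytope with $O(1)$ facets can be listed in time $\widetilde O(1)$ each [Len83]. Linear programs given by a separation oracle can be solved with $\widetilde O(1)$ oracle calls [GLS88].

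**Priced instances.** Our subproblems have the following form.

**Definition 4.** A *priced instance* $\nu$ consists of

- an item set $J$, with vectors $a_i\in\mathbb Z^d$ whose first coordinate is $w_i$;
- a *price* $u\in\mathbb Q^d$, a *budget* $H>0$ and a norm $\|\cdot\|$;
- a *window*, which is an interval of weights of length $O(W)$.

The last $d-1$ coordinates of a vector form its *label*. Items of equal weight have equal labels. The *anchor* is $x^0=\{i\in J:p_i>u\cdot a_i\}$, and we put $\ell_i=|p_i-u\cdot a_i|$. The *slope* is $\rho=\max\{H/W,\ H\|e\|,\ |u_1|\}$, and $\lambda=H/\rho$. We require
$$\textbf{(P1)}\ \ \sum_{i\in J}\big(\|a_i\|-\ell_i/H\big)_+\le1,\qquad\quad\textbf{(P2)}\ \ \lambda\ge\delta,\qquad\quad\textbf{(P3)}\ \ \mu_d\le1/\kappa .$$

For $g\subseteq J$ let $a(g)=\sum_{i\in g}a_i$ and $\ell(g)=\sum_{i\in g}\ell_i$. A solution $x\subseteq J$ *changes* the items of $x\triangle x^0$, and its *loss* is
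$$\mathrm{loss}_u(x)=\ell(x\triangle x^0)=p(x^0)+u\cdot(a(x)-a(x^0))-p(x).\tag{1}$$
We say that $\nu$ *covers* $x$ if $\mathrm{loss}_u(x)\le H$ and $w(x)$ lies in the window. By (P1),
$$\sum_{i\in g}\|a_i\|\le1+\ell(g)/H\qquad\text{for all } g\subseteq J.\tag{2}$$
Hence the vector of a covered solution lies in
$$\Omega=\{\tau\in\mathbb R^d:\|\tau-a(x^0)\|\le2,\ \tau_1\text{ is in the window}\}.$$

We measure an instance by
$$B=\{\tau:\|\tau\|\le1,\ |\tau_1|\le W\},\qquad V=|B\cap\mathbb Z^d|,\qquad\Phi=\prod_{j=1}^d(\kappa\mu_j)^{-1}.$$
The set $\Omega$ lies in a translate of $O(1)\cdot B$, and $\lambda e\in B$. Informally, $V/\delta$ is the length of the table of $\nu$ and $V\rho$ is its range. The potential $\Phi$ will bound the recursion depth. By (P3) we have $\Phi\ge1$, and by (G2) it is within a constant factor of $\kappa^{-d}$ times the volume of the unit ball.

**Representation.** We sort each weight class by profit and store prefix sums. The item set of every instance will meet each class in an interval. We store only these intervals, and we write $m=m(\nu)\le D$ for their number. A sum such as $\sum_{i\in J}(p_i-z\cdot a_i)_+$, together with a subgradient in $z$, can then be evaluated in time $\widetilde O(m)$.

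**Tables.** We call $\delta\mathbb Z\times\mathbb Z^{d-1}$ the *grid*. Since $\delta e\in B$, fact (G1) shows that a translate of $O(1)\cdot B$ contains $O(V/\delta)$ grid points.

**Definition 5.** A *table* is a set of pairs $(\tau,y)$, where $\tau$ is a grid point and $y\in\mathbb Q$. It is *valid* for $J$ if $y\le\mathrm{OPT}_J(\tau_1)$ for every pair. It *captures $x$ with error $E$* if it contains a pair $(a(x)+\theta e,\,y)$ with $|\theta|\le E\delta$ and $y\ge p(x)-E$.

## 3 Knapsack algorithm for few changes

**Lemma 6.** *Let $\nu$ be a priced instance, let $J=J^\circ\cup J^{\rm out}$ be a partition, and let $T^\circ$ be a valid table for $J^\circ$. In expected time*
$$K^{O(1)}\Big(|T^\circ|+m+\frac V\delta\sqrt{D(1+\delta\rho)}\Big)$$
*we can compute a valid table $T$ for $J$ of size $O(K^4V/\delta)$ with the following property. Suppose that $x$ is covered by $\nu$ and changes at most $4K$ items of $J^{\rm out}$, and that $T^\circ$ captures $x\cap J^\circ$ with error $E\le K^3/2$. Then with high probability $T$ captures $x$ with error $E+40K^2$.*

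*Proof.* **Color coding.** Let $k=4K$. In each weight class of $J^{\rm out}$, keep the $k$ additions to the anchor and the $k$ removals from it that have the smallest $\ell_i$. We may assume that $x$ uses only these, because exchanging changes within a class preserves $a(x)$. Discard changes with $\ell_i>H$ or $\|a_i\|>2$, since $x$ uses none of them. Represent a change by the profit $\pm p_i$ and the vector $\pm a_i$, with its first coordinate rounded up to a multiple of $\delta$.

Color the changes randomly with $k^2$ colors. With probability at least $1/2$, the changes of $x$ receive distinct colors. Shift $T^\circ$ by the profit and the rounded-up vector of $x^0\cap J^{\rm out}$. Then make one *pass* per color, in which every pair is extended by at most one change of that color. The result is valid. We repeat this $O(\log U)$ times and keep the best value at each grid point.

It remains to implement a pass so that it increases the error by at most $2$.

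**Truncation.** Put $B^+=B+[-K^4\lambda,K^4\lambda]e$ and $H^+=\lceil K^4(H+1)\rceil$. Since $\lambda e\in B$, a translate of $O(1)\cdot B^+$ contains $O(K^4V/\delta)$ grid points.

Every intermediate solution on the way to $x$ has loss at most $H$, and its weight is within $W$ of the window. So the pairs that capture it with error at most $K^3$ lie in one known translate $\mathcal T$ of $O(1)\cdot B^+$.

Define the *cost* of $(\tau,y)$ as $p(x^0)+u\cdot(\tau-a(x^0))-y$. Let $x'$ be an intermediate solution, let $|\theta|\le K^3\delta$ and let $0\le E'\le K^3$. By (1) and $\delta|u_1|\le H$, the pair $(a(x')+\theta e,\,p(x')-E')$ has cost in $[-H^+,H^+]$. We may therefore delete pairs outside $\mathcal T$, delete pairs of cost above $H^+$, and lower $y$ until the cost is at least $-H^+$. Applying a change adds to the cost a number in $[-H,2H]$ that depends only on the change. We round all costs up to integers, which adds at most $2$ to the error.

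**Flattening.** Let $C$ be a large constant. Let $N=O(K^4V/\delta)$ be a prime exceeding twice the number of grid points in $(C+1)B^+$. For a random $\zeta\in\mathbb Z_N^{d-1}$ define
$$\psi(\tau)=\tau_1/\delta+\zeta\cdot(\tau_2,\dots,\tau_d)\bmod N .$$
No nonzero grid point of $CB^+$ is $N$ times a grid point, because $CB^+$ would then contain more than $N$ grid points. So each is mapped to $0$ with probability at most $1/N$. We resample until none is. The map $\psi$ is then injective on $\mathcal T$.

Write the cost of each pair at position $\psi(\tau)$ of an $N$-periodic array $Y_0$, and write $\infty$ elsewhere. With $q=\lceil\delta\rho\rceil$, compute in linear time
$$Y_1[j]=\min\Big\{3H^+,\ \min_{r\ge0}\,(Y_0[j-r]+rq)\Big\}.$$
The sequence $Y_1[j]-qj$ is non-increasing. Since $H^+/q=O(K^4\lambda/\delta)=O(N)$, it has range $O(qN)$ over two periods. Thus Theorem 3 computes
$$Z[j]=\min_b\big(\mathrm{cost}(b)+Y_1[j-\psi(b)]\big)$$
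for all $j$, where $b$ ranges over the empty change and the $O(km)$ changes of the current color. This takes time $\widetilde O(km+N\sqrt{kmq})$. For each grid point $\tau\in\mathcal T$ with $Z[\psi(\tau)]\le H^+$, we output the pair at $\tau$ with that cost.

The terms with $r=0$ show that no required pair is missed. For validity, observe that an output does not come from the value $3H^+$. It therefore comes from an old pair at some $\tau'$, a change $b$ and a shift $r=O(H^+/q)$. The grid point $\tau-\tau'-b-r\delta e$ lies in $CB^+$ and is mapped to $0$, so it is zero. Since $q\ge\delta u_1$, the output has at least the weight, and at most the profit, of the old pair extended by $b$. ∎

## 4 Decomposing instances

### 4.1 Peeling

A priced instance is *reduced* if it also satisfies the following conditions.

- **(P4)** Every item has $\|a_i\|\le1/K$ and $\ell_i\le H/K$.
- **(P5)** Every proper subgroup of $\mathbb Z^d$ that contains $e$ misses the vectors of more than $\kappa^2$ items.

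By (P2) we have $\|e\|\le1/K$. So in a reduced instance $\mathbb Z^d$ is generated by $e$ and the $a_i$, all of which have norm at most $1/K$ and lie in $B$. Consequently $V=\Theta(\operatorname{vol}B)$, every nonzero $f\in\mathbb Z^d$ has $\|f\|_*\ge K$, and every point of $\mathbb R^d$ is within distance $d/K$ of $\mathbb Z^d$.

**Lemma 7.** *Given a priced instance $\nu$, in time $K^{O(1)}m$ we can compute a partition $J=J^\circ\cup J^{\rm out}$ and a reduced instance $\nu^\circ$ on $J^\circ$. The lattice of $\nu^\circ$ is a subgroup of $\mathbb Z^d$ containing $e$. The budget and slope are unchanged, and $V$ and $\Phi$ do not increase. If $\nu$ covers $x$, then $x$ changes at most $4K$ items of $J^{\rm out}$, and $\nu^\circ$ covers $x\cap J^\circ$.*

*Proof.* Move all items violating (P4) to $J^{\rm out}$. By (2), a covered solution changes at most $3K$ of them.

Now proceed in rounds. Let $\Gamma$ be the group generated by $e$ and the remaining items. Greedily select items that generate $\Gamma$ together with $e$, always from the lower ends of their intervals, and set them aside. Stop when $\kappa^2+1$ consecutive rounds have had the same $\Gamma$, and put back the items of these last rounds. This gives (P5) for $\Gamma$.

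A strictly monotone chain of subgroups generated by $O(\log U)$-bit vectors has length $O(\log U)$. Indeed, each step changes the rank, or changes the determinant by a factor of at least $2$. So each round selects $O(\log U)$ items, and there are $O(\kappa^2\log U)$ rounds. At most $K$ items remain set aside, and we move them to $J^{\rm out}$.

Since $e\in\Gamma$, we have $\Gamma=\mathbb Z\times\Gamma'$. Express the labels in a basis of $\Gamma'$, and restrict the price and the norm to the span of $\Gamma$. Shift the window by $-w(x^0\cap J^{\rm out})$ and extend it by $W$ on both sides. Properties (P1) and (P2) are inherited, and (P3) follows from (P4) and (P5).

Passing to a subgroup does not decrease any successive minimum. If the rank drops, then the factors that disappear from $\Phi$ are at least $1$ by (P3). Thus $\Phi$ does not increase. ∎

For the rest of Section 4, let $\nu$ be reduced.

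### 4.2 Lifting

To represent unused capacity, let $J^+$ consist of $J$ and $\lfloor\lambda\rfloor$ *dummy* items. A dummy has vector $e$ and profit $0$, and we define its $\ell_i$ to be $0$. The *size* of a real item is $\|a_i\|+\ell_i/H$. The size of a dummy is $1/\lambda$, which is at least $\|e\|$. A set $g\subseteq J^+$ is *cheap* if $\ell(g)\le2H$. By (2), a cheap set has total size at most $6$.

For a frequency $\xi\in\mathbb R^d/\mathbb Z^d$, let $\operatorname{dist}(\xi)=\min_{f\in\mathbb Z^d}\|\xi-f\|_*$. The *$\xi$-mass* of $g$ is $\sum_{i\in g}\langle\xi\cdot a_i\rangle$. For an integer $A\ge1$, call $\xi$ *$A$-flat* if
$$\sum_{i\in J^+}\big(\langle\xi\cdot a_i\rangle/A-\ell_i/H\big)_+\le1.\tag{3}$$
If $\xi$ is $A$-flat, then every cheap set has mass at most $3A$. If it is not, then some cheap set has mass at least $A$. To find one, collect items with a positive term in (3) until the mass first reaches $A$.

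A *$\xi$-bundle* is a set whose mass lies in $[1/4,3/4]$. A set of mass at least $A$ contains $A$ disjoint bundles. The *vector* of a bundle is $b=\sum\pm a_i$, with signs chosen so that $\xi\cdot(\pm a_i)\equiv\langle\xi\cdot a_i\rangle\pmod 1$. Thus $\langle\xi\cdot b\rangle\ge1/4$. For $A\le K$, testing (3) and finding $A$ bundles takes time $K^{O(1)}m$.

**Lemma 8.** *There is an $L=\Theta(\log U)$ for which no sequence $(\xi_1,b_1),\dots,(\xi_L,b_L)$ with $b_j\in\mathbb Z^d$ and $\|b_j\|\le6$ satisfies*
$$\langle\xi_j\cdot b_j\rangle\ge\tfrac14\ \text{ for all } j\qquad\text{and}\qquad\langle\xi_j\cdot b_i\rangle\le\tfrac1{8L}\ \text{ for all } i<j .$$

*Proof.* Consider a nontrivial combination of the $b_i$ with coefficients in $\{-1,0,1\}$, and let $j$ be its last index. Its product with $\xi_j$ is not an integer, so it is nonzero. Hence the $2^L$ subset sums are distinct. They lie in a ball of radius $6L$, which contains $L^dU^{O(1)}$ lattice points. This is impossible when $L/\log U$ is a large enough constant. ∎

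Call $\nu$ *smooth* if no frequency with $\operatorname{dist}(\xi)\ge\kappa^3$ is $R^4$-flat. The following condition will hold in both of our applications:
$$\delta=K,\qquad\text{or the unit ball lies in }\{|\tau_1|\le W\}.\tag{4}$$

**Lemma 9.** *Assume (4). There is a randomized algorithm running in time $K^{O(1)}(m+V/\delta)$ that either fails or returns an $R^5$-flat frequency $\xi$ with $\operatorname{dist}(\xi)\ge\kappa^2$. If $\nu$ is not smooth, then with high probability it does not fail.*

*Proof.* Let $\pi$ be the functional $\tau\mapsto\tau_1$, and put $Q=\|\pi\|_*/W$. By (G3), the unit ball has volume $O(V\max\{1,Q\})$.

The frequency $\kappa^2\pi/\|\pi\|_*$ has distance exactly $\kappa^2$. If it is $R^5$-flat, return it. Otherwise we obtain a cheap set of mass at least $1$. Each item contributes at most $\kappa^2\hat w/\|\pi\|_*\le1/Q$ to this mass, so the set has at least $Q$ items. The dummies also form a cheap set. Hence we know a cheap set $g$ with $|g|\ge\max\{Q,\delta\}$.

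**Candidates.** Suppose that $\xi^*$ is $R^4$-flat and $\operatorname{dist}(\xi^*)\ge\kappa^3$. Let $a$ be the vector of a random item of $g$, and put $\theta=18R^4/|g|$. By Markov's inequality, $\langle\xi^*\cdot a\rangle+\|a\|\le\theta$ with probability at least $1/2$. In that case the dual unit ball around $\xi^*$ is contained in the set $\{\xi:\langle\xi\cdot a\rangle\le\theta\}$, whose measure is at most $2\theta$.

Sample $O(\theta V\max\{1,Q\})$ candidates uniformly from this set, with $O(\log U)$ bits of precision. By (4), their number is $K^{O(1)}V/\delta$. By (G2), with constant probability some candidate $\xi'$ is within distance $1$ of $\xi^*$. Then $\operatorname{dist}(\xi')\ge\kappa^2$, and every cheap set has $\xi'$-mass at most $3R^4+6$.

**Elimination.** Delete all candidates of distance below $\kappa^2$. While a candidate $\xi$ remains, return it if it is $R^5$-flat. Otherwise find $R^5$ disjoint $\xi$-bundles in a cheap set, and let $b$ be the vector of a random one. Delete every candidate $\eta$ with $\langle\eta\cdot b\rangle>1/(8L)$.

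By Lemma 8 there are fewer than $L$ deletion rounds. In each of them the expectation of $\langle\xi'\cdot b\rangle$ is $O(1/R)$. So $\xi'$ is deleted with probability $O(L^2/R)$, and otherwise the procedure must return a frequency. We repeat everything $O(\log U)$ times. ∎

**Lemma 10.** *Let $\xi$ be $R^5$-flat with $\operatorname{dist}(\xi)\ge\kappa^2$. By appending one coordinate to the vectors we obtain a priced instance $\nu'$ that covers the same solutions as $\nu$ and satisfies*
$$H'=H,\qquad\rho'\le2\rho,\qquad V'=O(R^5V),\qquad\Phi'=O(R^5\Phi/\kappa).$$

*Proof.* Choose a representative of $\xi$ with $|\xi_1|\le1/2$. Append to $a_i$ an integer nearest to $\xi\cdot a_i$, append $0$ to $u$, and put
$$\|(a,c)\|'=\tfrac12\big(\|a\|+|\xi\cdot a-c|/R^5\big).$$
Losses do not change. Averaging (P1) and (3) gives (P1) for $\nu'$. The dummy terms of (3) give $|\xi_1|\le R^5/\lfloor\lambda\rfloor$, so $\|(e,0)\|'\le1/\lfloor\lambda\rfloor$. This implies (P2) and $\rho'\le2\rho$. Both $V$ and the volume of the unit ball grow by a factor $O(R^5)$, and the dimension grows by one. This gives the bounds on $V'$ and $\Phi'$.

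It remains to prove (P3). Suppose it fails. By (G2), some nonzero $(f,r)\in\mathbb Z^d\times\mathbb Z$ has dual norm
$$2\max\{\|f+r\xi\|_*,\ |r|R^5\}=O(\kappa).$$
We have $r\ne0$, since otherwise $\|f\|_*\ge K$. Thus $\xi$ is within distance $O(\kappa/|r|)$ of $-f/r$. Since $\operatorname{dist}(\xi)\ge\kappa^2$, the vector $f/r$ is not integral, and so $\{a\in\mathbb Z^d:f\cdot a/r\in\mathbb Z\}$ is a proper subgroup.

This subgroup misses more than $\kappa^2$ items of $J^+$: by (P5) if it contains $e$, and because of the dummies if it does not. For each missed item,
$$\langle\xi\cdot a_i\rangle\ge\frac1{|r|}-O\Big(\frac{\kappa}{|r|K}\Big)\ge\frac1{2|r|}.$$
Its term in (3) is therefore at least $1/(2|r|R^5)-1/K=\Omega(1/\kappa)$. The sum in (3) is then $\Omega(\kappa)$, a contradiction. ∎

### 4.3 Rounding in smooth instances

A smooth instance has a small reserve of items that can correct every small rounding error. We only need this reserve to exist.

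**Lemma 11.** *If $\nu$ is smooth, then there are a set $I\subseteq J^+$ of total size at most $R^{-3}$ and a subset $x_I\subseteq I$ with the following property. For every $\eta\in\mathbb Z^d$ with $\|\eta\|\le d/K$, some subset of $I$ has vector $a(x_I)+\eta$.*

*Proof.* Call $\xi$ *far* if $\operatorname{dist}(\xi)\ge\kappa^3$. Every far frequency has a cheap set of mass at least $R^4$.

Color $J^+$ randomly with $N=L^5$ colors. Take a $1$-net of the far frequencies of size $U^{O(1)}$. By Chernoff's bound, there is a coloring in which the cheap set of every net point has mass at least $R^4/(2N)$ in every color. Moving the frequency by distance $1$ changes these masses by at most $6$. So for every far $\xi$, every color contains $\Omega(R^4/N)$ disjoint $\xi$-bundles within a cheap set. One of them has size $O(N/R^4)$.

We select bundles in $L^4$ rounds. Within a round, suppose that some far $\xi$ satisfies $\langle\xi\cdot b\rangle\le1/(8L)$ for all vectors $b$ selected so far in this round. Then we select a $\xi$-bundle of size $O(N/R^4)$ from an unused color. By Lemma 8, a round ends after fewer than $L$ selections, so the colors suffice.

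The selected bundles are disjoint. Their union $I$ has size $O(N^2/R^4)\le R^{-3}$. From each bundle we may take either the items with sign $+$ or those with sign $-$. So, up to a fixed translation, every subset sum of the selected vectors $b_j$ is the vector of a subset of $I$.

Let $X$ be a uniformly random subset sum of the $b_j$, and let $\varphi(\xi)=\mathbb E\exp(2\pi\mathrm i\,\xi\cdot X)$. For far $\xi$, each round has a vector with $\langle\xi\cdot b_j\rangle>1/(8L)$. Hence
$$|\varphi(\xi)|=\prod_j|\cos(\pi\,\xi\cdot b_j)|\le\exp(-\Omega(L^2)).$$
The dual ball of radius $\kappa^3$ embeds in the torus, since nonzero integer vectors have dual norm at least $K$. Fourier inversion therefore gives, for $y\in\mathbb Z^d$,
$$\Pr[X=y]=f(y)\pm\exp(-\Omega(L^2)),\qquad f(y):=\int_{\|\xi\|_*<\kappa^3}\varphi(\xi)\exp(-2\pi\mathrm i\,\xi\cdot y)\,d\xi .$$

The function $f$ is real on $\mathbb R^d$. Let $S=\sup|f|$. Since $X$ takes $U^{O(1)}$ values, we have $S\ge U^{-O(1)}$, so the error term is $o(S)$.

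Bernstein's inequality [Boa54, Chapter 11] states that a bounded function on $\mathbb R$ with frequencies in $[-s,s]$ has derivative at most $2\pi s$ times its supremum. Applied along lines, it shows that $f$ changes by $O(\kappa^3S/K)=o(S)$ over distance $d/K$. So some lattice point $y_0$ has $|f(y_0)|=(1-o(1))S$. This value is positive because probabilities are nonnegative. It follows that $\Pr[X=y]>0$ for every lattice point $y$ within distance $d/K$ of $y_0$. ∎

We now consider other prices near $u$. Let $\mathcal Z=\{z:\|z-u\|_*\le RH\}$. For $\sigma\in\mathbb R^d$ define
$$G_\sigma(z)=z\cdot\sigma+\sum_{i\in J}(p_i-z\cdot a_i)_++\delta|z_1|,\qquad F(\sigma)=\min_{z\in\mathcal Z}G_\sigma(z),$$
$$\mathcal Z_h(\sigma)=\{z\in\mathcal Z:G_\sigma(z)\le F(\sigma)+h\}.$$
The convex function $G_\sigma$ is the dual objective of the fractional problem with target $\sigma$ in which the weight may be off by $\delta$. For all $x\subseteq J$ and all $z$,
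$$G_{a(x)}(z)-p(x)=\mathrm{loss}_z(x)+\delta|z_1|.\tag{5}$$
If $\|\tau-\sigma\|\le R^{-3}$ and $z\in\mathcal Z$, then
$$G_\tau(z)=G_\sigma(z)+u\cdot(\tau-\sigma)\pm H/R^2.\tag{6}$$
Call $\sigma$ *interior* if $\mathcal Z_{3H}(\sigma)$ does not meet the boundary of $\mathcal Z$.

**Lemma 12.** *Let $\nu$ be smooth, let $\sigma$ be interior, and let $\tau\in\mathbb Z^d$ satisfy $\|\tau-\sigma\|\le R^{-3}$. Then*
$$\mathrm{OPT}_J(\tau_1+\delta)\ge F(\sigma)+u\cdot(\tau-\sigma)-H/R .$$

*Proof.* Take $I$ and $x_I$ from Lemma 11, and consider the linear program
$$\max\Big\{\sum_{i\in J\setminus I}p_iy_i\ :\ \sum_{i\in J\setminus I}y_ia_i=\tau-a(x_I)+\theta e,\ \ 0\le y_i\le1,\ \ |\theta|\le\delta\Big\}.$$
Its dual objective is
$$G'(z)=G_\tau(z)-z\cdot a(x_I)-\sum_{i\in I\cap J}(p_i-z\cdot a_i)_+ .$$
For $z\in\mathcal Z$ and every item of $J^+$, including the dummies, $|p_i-z\cdot a_i|$ is at most $2RH$ times the size of the item. Together with (6), this gives
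$$G'(z)=G_\sigma(z)+u\cdot(\tau-\sigma)-p(x_I)\pm O(H/R^2)\qquad\text{for }z\in\mathcal Z .$$
Since $\sigma$ is interior, the minimum of $G'$ over $\mathcal Z$ is not attained on the boundary. By convexity it is a global minimum. By duality, the program is feasible and has value at least $F(\sigma)+u\cdot(\tau-\sigma)-p(x_I)-O(H/R^2)$.

An optimal vertex has at most $d$ fractional variables, counting $\theta$. Round them down to obtain a set $x_1\subseteq J\setminus I$ and an integer $\theta'\le\delta$. The vector
$$\eta=\tau-a(x_I)+\theta'e-a(x_1)$$
is integral and has norm at most $d/K$. Choose $x_2\subseteq I$ with $a(x_2)=a(x_I)+\eta$. Then $a(x_1\cup x_2)=\tau+\theta'e$, so the real items of $x_1\cup x_2$ weigh at most $\tau_1+\delta$.

By (P4) and $|u_1|\le H/K$, rounding lost profit $u\cdot\eta\pm O(H/K)$. Replacing $x_I$ by $x_2$ gained $u\cdot\eta\pm O(H/R^2)$. All error terms together are less than $H/R$. ∎

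### 4.4 Splitting

Lemma 12 takes care of solutions that are interior and clearly worse than the fractional optimum. We cover the others by new instances. Their shapes come from the following seminorms, which are a dual form of Macbeath regions. For fixed $h>0$ let
$$|a|_\sigma=\frac1h\max_{z,z'\in\mathcal Z_h(\sigma)}(z-z')\cdot a,\qquad E_\sigma(z)=\frac{G_\sigma(z)-F(\sigma)}h .$$

**Lemma 13.** *If $|\tau-\sigma|_\sigma\le1/4$, then for all $z\in\mathcal Z$,*
$$-\tfrac14\max\{1,E_\sigma(z)\}\ \le\ E_\tau(z)-E_\sigma(z)\ \le\ \tfrac14\max\{1,E_\sigma(z)\}+\tfrac14 .$$
*In particular $\mathcal Z_h(\sigma)\subseteq\mathcal Z_{2h}(\tau)$ and $\mathcal Z_h(\tau)\subseteq\mathcal Z_{2h}(\sigma)$, and the seminorms $|\cdot|_\sigma$ and $|\cdot|_\tau$ agree within a factor of $2$.*

*Proof.* Let $z_0$ minimize $G_\sigma$ over $\mathcal Z$. By convexity, $z_0+(z-z_0)/\max\{1,E_\sigma(z)\}$ lies in $\mathcal Z_h(\sigma)$. Therefore
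$$\frac{G_\tau(z)-G_\tau(z_0)}h=E_\sigma(z)+\frac{(z-z_0)\cdot(\tau-\sigma)}h=E_\sigma(z)\pm\tfrac14\max\{1,E_\sigma(z)\}.$$
The minimum of the left side over $z$ thus lies in $[-1/4,0]$, which gives the inequalities and the inclusions. The last claim follows because $\mathcal Z_h$ contains a translate of $\frac12\mathcal Z_{2h}$. ∎

**Lemma 14.** *In time $K^{O(1)}(m+V/\delta)$ we can compute a table $T_0$ and $O(\kappa)$ priced instances, called children, with the same items and vectors as $\nu$. Each child is a fine child or a boundary child, and the following hold.*

- *(a) If $\nu$ is smooth, then $T_0$ is valid.*
- *(b) Every solution covered by $\nu$ is covered by a child or captured by $T_0$ with error $2$.*
- *(c) Fine children exist only if $H>1$, and they have $H'=4H/R$ and $\Phi'=O(\Phi)$. Boundary children have $H'=12H$ and $\Phi'=O(\Phi/R)$.*
- *(d) Summed over the children, $\sum V'=O(V)$ and $\sum V'\rho'=O(V\rho\log U)$.*

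The count of children and the time bound assume $d\le2d_0+1$, which Lemma 15 will justify.

*Proof.* **Construction.** Take an $R^{-3}$-net of $\Omega$. It has $O(R^{3d})=O(\kappa)$ points.

Consider an interior net point $\sigma$ and a lattice point $\tau\in\Omega$ within distance $R^{-3}$ of it. We give the value $F(\sigma)+u\cdot(\tau-\sigma)-H/R$ to the grid point $\tau+\theta e$ with $\theta\in[\delta,2\delta)$. The table $T_0$ keeps the largest value at each grid point. For a fixed $\sigma$ and grid point, the eligible $\tau$ form an interval, so the best one is found in time $\widetilde O(1)$. Lemma 12 gives (a).

We construct fine children with $h=H/R$, provided that $H>1$, and boundary children with $h=3H$. A net point $\sigma$ is a *candidate* if

1. $G_\sigma(u)\le F(\sigma)+3H$;
2. $\delta|z_1|\le3h$ for all $z\in\mathcal Z_h(\sigma)$; and
3. in the case $h=3H$, the point $\sigma$ is not interior.

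Scan the candidates, and *select* $\sigma$ unless $|\sigma-\bar\sigma|_{\bar\sigma}\le1/4$ for a point $\bar\sigma$ already selected for the same $h$.

For a selected $\sigma$, find a simplex on vertices of $\mathcal Z_h(\sigma)$ whose volume is within a constant factor of the largest possible. Let $u'$ be its centroid. For $d$ of its vertices $z_j$, put $v_j=(z_j-u')/d$. Then $u'\pm v_j\in\mathcal Z_h(\sigma)$, and $\mathcal Z_h(\sigma)-u'$ lies in a constant dilate of the convex hull of the $\pm v_j$. The child has the window of $\nu$, price $u'$, budget $H'=4h$, and norm
$$\|a\|'=\frac1{dH'}\sum_{j=1}^d|v_j\cdot a|=\Theta(|a|_\sigma).$$
Each net point requires $O(1)$ linear programs in dimension at most $d+1$, and hence time $\widetilde O(m)$.

**The children are priced instances.** Let $\sigma$ be a candidate, and let $\|v\|_*\le H$. By (P1), (P2) and $\sigma\in\Omega$,
$$G_\sigma(u+v)-G_\sigma(u)\le v\cdot(\sigma-a(x^0))+\sum_{i\in J}(|v\cdot a_i|-\ell_i)_++\delta|v_1|\le4H .$$
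So $\mathcal Z_{7H}(\sigma)$ contains the dual ball of radius $H$ around $u$. By convexity, $\mathcal Z_h(\sigma)$ contains a dual ball of radius $h/7$. It is also contained in $\mathcal Z$. Therefore
$$\tfrac14\|a\|\le|a|_\sigma\le2R^2\|a\|.\tag{7}$$
The upper bound gives (P3), because $\mathbb Z^d$ is generated by vectors of norm at most $1/K$. These generators have weight at most $W$, so also $V'=\Theta(\operatorname{vol}B')$.

Let $\ell_i'=|p_i-u'\cdot a_i|$. The identity $(y-s)_++(y+s)_+-2y_+=(|s|-|y|)_+$ gives
$$\sum_{i\in J}(|v_j\cdot a_i|-\ell'_i)_+\le G_\sigma(u'+v_j)+G_\sigma(u'-v_j)-2G_\sigma(u')\le2h .$$
Averaging over $j$ and dividing by $H'$ proves (P1). By condition 2, both $|u'\cdot e|$ and $|v_j\cdot e|$ are at most $3h/\delta$. This proves (P2).

**Proof of (b).** Let $x$ be covered by $\nu$. Put $\tau=a(x)$, let $\sigma$ be a net point within distance $R^{-3}$ of $\tau$, and define
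$$\mathrm{gap}=F(\sigma)+u\cdot(\tau-\sigma)-p(x).$$
By (5) and (6), we have $\mathrm{gap}\ge-H/R^2$ and
$$\big(G_\sigma(u)-F(\sigma)\big)+\mathrm{gap}=\mathrm{loss}_u(x)+\delta|u_1|\le2H .$$
So $\mathrm{gap}\le2H$, and condition 1 holds.

If $\sigma$ is interior, then $T_0$ has a pair at some $\tau+\theta e$ with $0\le\theta<2\delta$ and with value at least $p(x)+\mathrm{gap}-H/R$. This value is at least $p(x)-1$ if $\mathrm{gap}>H/R$ or $H\le1$, and then $x$ is captured.

In the remaining cases, take $h=H/R$ if $\sigma$ is interior and $h=3H$ if it is not. Then $\mathrm{gap}\le h$. By (5) and (6), for all $z\in\mathcal Z$,
$$\mathrm{loss}_z(x)+\delta|z_1|\le(E_\sigma(z)+2)\,h.\tag{8}$$
So condition 2 holds and $\sigma$ is a candidate. Some selected $\bar\sigma$, possibly $\sigma$ itself, satisfies $|\sigma-\bar\sigma|_{\bar\sigma}\le1/4$. By Lemma 13 its price $u'$ lies in $\mathcal Z_{2h}(\sigma)$. Now (8) gives $\mathrm{loss}_{u'}(x)\le4h$, so the child of $\bar\sigma$ covers $x$.

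**Proof of (c).** By (7), the unit ball of a child lies in a constant dilate of the unit ball of $\nu$. Hence $\Phi'=O(\Phi)$. For a boundary child, $\mathcal Z_{3H}(\sigma)$ contains $u$ and a point $u+v$ with $\|v\|_*=RH$. So its unit ball also lies in a slab $|v\cdot a|=O(H)$. By (G3) this saves a factor $\Omega(R)$ in volume.

**Proof of (d).** Fix one of the two values of $h$. For each selected $\sigma$ let
$$P_\sigma=\{\tau:|\tau-\sigma|_\sigma\le1/20,\ |\tau_1-\sigma_1|\le W\}.$$
Its volume is $\Theta(V')$. Suppose that $P_\sigma$ meets $P_{\bar\sigma}$ for an earlier selected point $\bar\sigma$. By Lemma 13 the two seminorms agree within a factor of $4$. Then $|\sigma-\bar\sigma|_{\bar\sigma}\le5/20$, which contradicts the selection of $\sigma$. So the sets $P_\sigma$ are disjoint. By (7) they all lie in one translate $B^*$ of $O(1)\cdot B$. This proves $\sum V'=O(V)$.

For the second bound, let $s_\sigma=\max\{|z_1-u_1|:z\in\mathcal Z_h(\sigma)\}$. Then $s_\sigma\le RH\|e\|\le R\rho$, and the child has slope $\rho'=O(\rho+s_\sigma)$. We show that children with large $s_\sigma$ occupy little volume.

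The function
$$\Delta(\tau)=G_\tau(u)-F(\tau)=\max_{z\in\mathcal Z}\big(G_\tau(u)-G_\tau(z)\big)$$
is a maximum of affine functions of $\tau$. Hence $S=\{\tau\in B^*:\Delta(\tau)\le5H\}$ is convex. By condition 1 and Lemma 13, it contains every $P_\sigma$.

Let $\tau\in P_\sigma$, and let $z$ attain the maximum that defines $s_\sigma$. Then $z\in\mathcal Z_{2h}(\tau)$. So for one of the two signs and all $\theta\ge0$,
$$\Delta(\tau\pm\theta e)\ge G_\tau(u)-G_\tau(z)+\theta s_\sigma\ge\theta s_\sigma-6H .$$
Thus $\tau$ is within $11H/s_\sigma$ of an endpoint of the chord of $S$ through $\tau$ in direction $e$. By (G3), the projection of $S$ along $e$ has volume $O(V/\lambda)$. It follows that for every $s>0$,
$$\sum_{\sigma:\ s_\sigma\ge s}\operatorname{vol}P_\sigma=O\Big(\frac Hs\cdot\frac V\lambda\Big)=O\Big(\frac{V\rho}s\Big).$$
Each of the $O(\log R)$ dyadic ranges of $s_\sigma$ between $\rho$ and $R\rho$ therefore contributes $O(V\rho)$ to $\sum V'\rho'$. The children with $s_\sigma\le\rho$ contribute $O(V\rho)$ by the first bound. ∎

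## 5 Knapsack algorithm for general instances

**Algorithm 1.** $\mathrm{Solve}(\nu)$ returns a table for the priced instance $\nu$.

1. Compute $\nu^\circ$ and $J^{\rm out}$ by Lemma 7.
2. If $\nu^\circ$ has no items, put $T^\circ=\{(0,0)\}$ and go to step 5.
3. Run Lemma 9 on $\nu^\circ$. If it returns a frequency, build $\nu'$ by Lemma 10. Let $T^\circ$ be $\mathrm{Solve}(\nu')$ with the last coordinate deleted, and go to step 5.
4. Apply Lemma 14 to $\nu^\circ$. Let $T^\circ$ be the union of $T_0$ and the tables $\mathrm{Solve}(\nu')$ of all children $\nu'$.
5. Rewrite $T^\circ$ in the coordinates of $\nu$, and return the table computed by Lemma 6.

We run the algorithm on a one-dimensional root instance with $\Phi,H\le U^3$. We assume that (4) holds for all instances that arise.

### 5.1 Correctness of Algorithm 1

**Lemma 15.** *The recursion has depth $O(1)$, and every path contains at most $2d_0$ lifts.*

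*Proof.* By Lemmas 7, 10 and 14, one recursive step changes $\Phi$ and $H$ by the following factors.

| Step | Factor for $\Phi$ | Factor for $H$ |
|---|---|---|
| lift | $O(\kappa^{-1/2})$ | $O(1)$ |
| boundary child | $O(1/R)$ | $O(1)$ |
| fine child | $O(1)$ | $O(1/R)$ |

Consider an initial part of a path with at most $100d_0^2$ steps and at most $2d_0+1$ lifts. On this part the dimension is bounded, and bit lengths grow by a constant factor per step. So the conventions of Section 2 apply, and the product of all hidden constants is $O(1)$.

We always have $\Phi\ge1$, and $O(U^3)\le\kappa^{d_0}$. Hence this part contains at most $2d_0$ lifts and at most $11d_0^2$ boundary steps. Fine steps are taken only when $H>1$, so there are at most $11d_0^2+1$ of them. Neither of the two limits is reached, and so these bounds hold for the whole path. ∎

**Lemma 16.** *Fix a solution $x$ covered by the root. With high probability, the output is valid and captures $x$ with error $K^3$.*

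*Proof.* The recursion has $U^{O(1)}$ nodes. By Lemma 9, with high probability step 4 is applied only to smooth instances. Validity then follows from Lemmas 6 and 14(a).

By Lemmas 7, 10 and 14(b), we can follow the successive restrictions of $x$ down one path of covering instances. The path ends when the restriction is captured in step 2 or by a table $T_0$. On the way back up, Lemma 6 adds $40K^2$ to the error per level. The total error is $O(K^2)\le K^3/2$. ∎

### 5.2 Running time of Algorithm 1

**Lemma 17.** *Let $V$ and $\rho$ refer to the root. The expected running time is*
$$K^{O(1)}\Big(D+\sum_\nu m(\nu^\circ)+\sqrt D\cdot\frac V\delta+\sqrt{D\cdot\frac V\delta\cdot V\rho}\Big).$$
*Moreover, $\sum_\nu V_\nu\le K^{O(1)}V$. Both sums range over all nodes of the recursion.*

*Proof.* Give a node that has $j$ lifts above it the multiplier $R^{5(2d_0-j)}$, which lies between $1$ and $\kappa$. By Lemmas 7, 10 and 14(d), the weighted sum of the $V_\nu$ grows by a factor $O(1)$ from one level to the next. The weighted sum of the $V_\nu\rho_\nu$ grows by a factor $O(\log U)$. Hence
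$$\sum_\nu V_\nu=O(\kappa V),\qquad\sum_\nu V_\nu\rho_\nu=\widetilde O(\kappa V\rho).$$

Charge the reading of each returned table to the node that produced it. Then a node costs
$$K^{O(1)}\Big(m(\nu)+\sqrt D\,\frac{V_\nu}\delta+\sqrt{D\cdot\frac{V_\nu}\delta\cdot V_\nu\rho_\nu}\Big).$$
Each node $\nu$ has $O(\kappa)$ children, and each of them has $m=m(\nu^\circ)$. Summing, with the Cauchy–Schwarz inequality for the last term, gives the claim. ∎

Restarting after twice the expected time turns this into a worst-case bound, at a logarithmic cost.

*Proof of Theorem 1.* First assume $w_{\max}\le p_{\max}$. We may also assume that not all items fit. Let $U=n\,w_{\max}p_{\max}$, increased to a large constant if necessary. Let $\delta=K$, so that (4) holds. Multiply the weights and the capacity by $K^5$, and the profits by $K^4$. Let $\hat p$ be the largest scaled profit.

Let $u$ be the profit-to-weight ratio of the first item that does not fit in the greedy order. The fractional optimum equals $ut+\sum_i(p_i-uw_i)_+$, and it is at most $\mathrm{OPT}+\hat p$. So every optimal solution has loss at most $\hat p$.

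Delete the items with $uw_i-p_i>\hat p$, since no optimal solution uses them. Let $\hat w$ be the largest remaining weight. Then $u\hat w\le2\hat p$. The remaining items still do not all fit, so an optimal solution has weight in $[t-\hat w,t]$.

The root has this window, price $u$, budget $H=2\hat p$ and norm $|\tau|/(n\hat w)$. It satisfies (P1)–(P3), it has $\Phi,H\le U^3$, and it covers an optimal solution. Moreover $V=O(W)$ and $\rho\le2\hat p/\hat w$. Hence
$$V/\delta\le K^{O(1)}w_{\max},\qquad V\rho\le K^{O(1)}p_{\max}.$$

Let $y$ be the largest value among the output pairs with $\tau_1\le t+K^4$. All weights and $t$ are multiples of $K^5$, so validity gives $y\le\mathrm{OPT}$. Lemma 16 gives $y\ge\mathrm{OPT}-K^3$. The original optimum is therefore $\lceil y/K^4\rceil$.

The item vectors of a reduced instance lie in its body $B$. Thus $m(\nu^\circ)\le V_\nu$, and by Lemma 17 the total time is
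$$\widetilde O(n)+K^{O(1)}\sqrt X,\qquad\text{where } X=\min\{n,w_{\max}\}\cdot w_{\max}p_{\max}.$$
We have $U=O(\max\{n,X\}^2)$. For small enough $\beta$, the second term is $O(X^{1/2+\gamma})$ if $n\le X$, and it is $O(n)$ otherwise.

Now assume $p_{\max}<w_{\max}$. By taking complements, $\mathrm{OPT}\ge v$ holds if and only if some set has profit at most $\sum_ip_i-v$ and weight at least $\sum_iw_i-t$. This is a Knapsack problem with weights and profits exchanged. We solve it by the first case and binary search over $v$. ∎

## 6 Weak approximation

For Theorem 2 we use a resolution $\delta$ much larger than $K$. An instance may then have far more distinct weights than table entries, so we need one additional step.

**Lemma 18.** *Let $\nu$ be a priced instance whose weights are at least $\delta$ and whose unit ball lies in $\{|\tau_1|\le W\}$. In time $\widetilde O(m)$ we can find a set $J'\subseteq J$ of $O(K(V/\delta)^2)$ items with the following property. For every covered $x$ there is a solution $x'$ that has the same label, changes only items of $J'$, and satisfies*
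$$|w(x')-w(x)|\le\delta,\qquad p(x')\ge p(x),\qquad\mathrm{loss}_u(x')\le2H .$$

*Proof.* Items of norm above $2$ are never changed. For each power of two $r\le2$, consider the items with norm in $(r/2,r]$. By (2), a covered solution changes at most $4/r$ of them.

Suppose there is such an item, with vector $a$. The points $ja+\theta e$, for integers $0\le j\le1/r$ and $0\le\theta<\delta$, are distinct and lie in $2B$. So $1/r=O(V/\delta)$, and only $O(\log U)$ values of $r$ occur.

Group the items of scale $r$ by label, by membership in the anchor, and by weight in buckets of length $r\delta/K$. There are $O(V\|e\|)$ labels, since each contributes at least $1/\|e\|$ lattice points to $3B$. For a fixed label the weights lie in an interval of length $2r/\|e\|$, which meets $O(K/(\delta\|e\|))$ buckets. So there are $O(KV/\delta)$ groups.

From each group keep $4/r$ items: the most profitable ones outside the anchor, and the least profitable ones inside it. They can be found by binary search on the profit, and the kept items again form intervals in the weight classes. Summing over $r$ gives the bound on $|J'|$.

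Obtain $x'$ by moving the changes of $x$ within each group to the best kept items. The label is unchanged and the profit does not decrease. The weight changes by at most $4\delta/K$ per scale, and so by at most $\delta$ in total. By (1), the loss grows by at most $\delta|u_1|\le H$. ∎

We insert this step at the start of every call to $\mathrm{Solve}$. We fix the items outside $J'$ as in the anchor, shift the window accordingly and extend it by $\delta$, double $H$, and halve the norm. At the end of the call we add the fixed items back to the table, rounding their weight up.

Properties (P1)–(P3) are preserved. The quantities $V$, $\rho$, $\Phi$ and $H$ grow by constant factors, and the error grows by $2$ per level. So Lemmas 15–17 remain true, and now
$$m(\nu^\circ)\le\min\{D,\ O(K(V_\nu/\delta)^2)\}\le K\sqrt D\cdot V_\nu/\delta.\tag{9}$$

*Proof of Theorem 2.* It suffices to achieve factors $1+O(\varepsilon)$, and we may assume that $1/\varepsilon$ is a large integer. Delete the items heavier than $t$.

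**Preprocessing.** Sort the items lighter than $\varepsilon t$ by decreasing profit-to-weight ratio. Merge consecutive ones into items of weight in $[\varepsilon t,2\varepsilon t)$, padding the weight of the last one if necessary. The light items of any solution can be replaced by a prefix of the merged items. This loses no profit and adds at most $3\varepsilon t$ weight.

Next, round the weights up to powers of $1+\varepsilon$, and enlarge $t$ by a factor $1+O(\varepsilon)$ to absorb all roundings of weights, including the one below. Keep only the $O(1/\varepsilon)$ most profitable items of each weight. Now $D\le\min\{n,\widetilde O(1/\varepsilon)\}$, and at most $U:=\varepsilon^{-3}$ items remain.

Put $\delta=K/\varepsilon$. Scale the weights so that $t=K^3\delta/\varepsilon$, and round them up to integers. Every weight is at least $\delta$, so this changes it by a factor of at most $1+\varepsilon$. Use the greedy algorithm to find $P$ with $\mathrm{OPT}\le P\le2\,\mathrm{OPT}$ for the new instance. Scale the profits so that $P=K^3/\varepsilon$, and round them down to multiples of $\varepsilon$. A feasible solution has $O(1/\varepsilon)$ items, so it loses $O(1)$ profit.

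**The root.** Take $\hat w=t$, window $[0,t]$, price $u=4P/t$, budget $H=5P$ and norm $|\tau|/(3t)$.

The items with $p_i>2Pw_i/t$ have total weight at most $t$, since otherwise the fractional optimum would exceed $2P$. Every other item has $\ell_i\ge2Pw_i/t\ge H\|a_i\|$. This proves (P1). It also shows that the anchor is feasible, so by (1) every feasible solution has loss at most $P+ut=H$. Properties (P2) and (P3) and the bounds $\Phi,H\le U^3$ are immediate. Both $V/\delta$ and $V\rho$ are $O(K^3/\varepsilon)$.

No step of the algorithm decreases norms by more than a constant factor. So every unit ball in the recursion lies in $\{|\tau_1|=O(t)\}$, and hence in $\{|\tau_1|\le W\}$. Thus (4) and the assumptions of Lemma 18 hold throughout.

**The result.** Return the largest value among the output pairs with $\tau_1\le t+K^3\delta=(1+\varepsilon)t$. By Lemma 16 it lies between $\mathrm{OPT}-K^3\ge(1-O(\varepsilon))\mathrm{OPT}$ and $\mathrm{OPT}((1+\varepsilon)t)$. By Lemma 17 and (9), the running time is $\widetilde O(n)+K^{O(1)}\sqrt D/\varepsilon$. Choose $\beta$ so small that $K^{O(1)}=O(\varepsilon^{-\gamma})$. Taking the median of $O(\log n)$ runs makes the failure probability polynomially small in $n$. ∎

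## A Sparse monotone min-plus convolution

As in [CDXZ22], we count witnesses modulo a random prime and then remove the false ones. The saving comes from enumerating false witnesses separately for each finite entry of the sparse sequence.

*Proof of Theorem 3.* Shift the values so that $Y$ takes values in $[0,M]$ and $\min_ic_i=0$. Discard the pairs with $c_i>M$.

**Scaling.** Let $Z^{(s)}$ be the answer when all values are divided by $2^s$ and rounded down. This sequence is non-increasing, and it is zero for $2^s>M$. Moreover,
$$2Z^{(s+1)}\le Z^{(s)}\le2Z^{(s+1)}+2 .$$
So it suffices to solve the following task $O(\log M)$ times. Given a non-increasing sequence $C$ with values in $[0,O(M)]$, count for each $j$ the indices $i$ for which
$$\Delta_i(j):=c_i+Y[j-x_i]-C[j]$$
is zero.

**Counting modulo a prime.** Put $P=8+\lceil\sqrt{aM/N}\rceil$, and choose a random prime $q\in[P,2P]$. One two-dimensional fast Fourier transform counts, for every $j$, the indices $i$ with $\Delta_i(j)\equiv0\pmod q$. This takes time $\widetilde O(a+NP)$. It remains to subtract the pairs $(i,j)$ for which $\Delta_i(j)$ is a nonzero multiple of $q$.

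**Removing false witnesses.** For fixed $i$, an *$s$-segment* is a maximal interval of indices $j$ on which both $\lfloor Y[j-x_i]/2^s\rfloor$ and $\lfloor C[j]/2^s\rfloor$ are constant. By monotonicity there are $O(M/2^s+1)$ such segments. Each splits into at most three $(s-1)$-segments, which binary search finds. On an $s$-segment, $\Delta_i$ varies by less than $2^{s+1}$.

Call an $s$-segment *suspicious* if the value of $\Delta_i$ at its left end is within $2^{s+2}$ of a nonzero multiple of $q$. Every suspicious $(s-1)$-segment lies in a suspicious $s$-segment.

Start with the largest $s$ for which $2^{s+2}<P$, and list all $O(a(M/P+1))$ segments of this level. Then refine the suspicious segments level by level. On a $0$-segment $\Delta_i$ is constant. So the false witnesses are found as a list of intervals, and we subtract them using a difference array.

A fixed $s$-segment is suspicious only if $q$ divides one of $O(2^s)$ fixed nonzero integers of magnitude $O(M+P)$. This has probability $\widetilde O(2^s/P)$. Hence each level has $\widetilde O(a(M/P+1))$ suspicious segments in expectation. The total expected time is
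$$\widetilde O(NP+aM/P+a)=\widetilde O\big(N+a+\sqrt{aNM}\big).\qquad∎$$
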